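\documentclass[preprint,3p]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\journal{}
\begin{document}
\begin{frontmatter}

\title{Sharp a priori estimates for semistable solutions of semilinear elliptic equations with measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a uniformly elliptic operator in divergence form with bounded measurable coefficients on a bounded Lipschitz domain $\Omega\subset\R^n$, and let $f$ be positive, nondecreasing, convex and superlinear. We show that semistable solutions of $-Lu=f(u)$ with zero boundary values satisfy the a priori estimate
$$f'(u)f(u)^{2+2\eps}\,e^{2\beta\int_0^u\sqrt{f''(s)/f(s)}\,ds}\in L^1(\Omega)$$
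for every $0\le\beta<1$, with an $\eps>0$ independent of $f$. This strengthens a theorem of Aghajani. We also prove that $\|f(u)\|_{H^1}\le C\|u\|_{L^1}$ in every dimension, with $C$ independent of $f$. For the Laplacian on a smooth domain this is a universal $H^3$ estimate. For measurable coefficients we obtain an $L^\infty$ bound when $n\le6$, with no further assumption on $f$. This range is optimal: for every $n\ge7$ we construct $L$ and $f$ whose extremal solution is unbounded.
\end{abstract}
\begin{keyword} Semistable solutions; Extremal solution; Measurable coefficients; Critical dimension.
\\
\textbf{MSC(2020)}. 35B45; 35B65; 35J61
\end{keyword}

\end{frontmatter}

\section{Introduction}
Let $\Omega\subset\R^n$, $n\ge2$, be a bounded Lipschitz domain. We are concerned with a priori bounds for the Dirichlet problem
\begin{equation}\label{P}
\left\{\begin{array}{ll} Lu+f(u)=0&\text{in }\Omega,\\ u=0&\text{on }\partial\Omega.\end{array}\right.
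\end{equation}
Here $Lu=\operatorname{div}(A(x)\nabla u)$, and the symmetric matrix $A$ is only assumed to be measurable and to satisfy
\begin{equation}\label{ell}
c_0|\xi|^2\le A(x)\xi\cdot\xi\le C_0|\xi|^2\qquad(x\in\Omega,\ \xi\in\R^n)
\end{equation}
with positive constants $c_0,C_0$. The nonlinearity satisfies
\begin{equation}\label{f1}
f\in C^2([0,\infty)),\qquad f(0)>0,\qquad f'\ge0,\qquad f''\ge0,
\end{equation}
and, when we say so,
\begin{equation}\label{f2}
\lim_{t\to\infty}f(t)/t=\infty.
\end{equation}
By a \emph{semistable solution} we mean a nonnegative weak solution $u\in H^1_0(\Omega)\cap L^\infty(\Omega)$ of \eqref{P} such that
\begin{equation}\label{st}
\int_\Omega f'(u)\eta^2\,dx\le\int_\Omega A\nabla\eta\cdot\nabla\eta\,dx\qquad\text{for all }\eta\in H^1_0(\Omega).
\end{equation}
As usual for a priori estimates, boundedness is a qualitative assumption, and no constant will depend on $u$.

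Such estimates apply to the extremal solution. Assume \eqref{f1}--\eqref{f2} and replace $f$ by $\lambda f$ in \eqref{P}. The supremum $\lambda^*$ of the values $\lambda$ for which there is a bounded solution is positive and finite. For $0<\lambda<\lambda^*$ the minimal solution $u_\lambda$ is semistable, and $u_\lambda$ increases to the \emph{extremal solution} $u^*$ as $\lambda\uparrow\lambda^*$; see \cite{BV,CSS,CR}.

When $L=\Delta$ and $\Omega$ is smooth, the boundedness of $u^*$ was proved by Nedev \cite{N} for $n\le3$, by Cabr\'e \cite{C} and Villegas \cite{V} for $n=4$, and by Cabr\'e, Figalli, Ros-Oton and Serra \cite{CFRS} in the optimal range $n\le9$. The last paper also gives a $W^{1,2+\gamma}$ estimate in every dimension. Erneta \cite{E1,E2} extended these results to Lipschitz coefficients and $C^{1,1}$ domains. The proofs in \cite{CFRS,E1,E2} test \eqref{st} with derivatives of $u$, which is not possible for measurable coefficients.

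For measurable coefficients and general $f$, the best results we know are those given by Nedev's argument: an $L^\infty$ bound for $n\le3$ and an $H^1_0$ bound for $n\le5$. More is known under further conditions on $f$. Put
$$\tau_-=\liminf_{t\to\infty}\frac{f(t)f''(t)}{f'(t)^2},\qquad\tau_+=\limsup_{t\to\infty}\frac{f(t)f''(t)}{f'(t)^2},\qquad\Phi(t)=\int_0^t\sqrt{\frac{f''(s)}{f(s)}}\,ds.$$
If $\tau_->0$, there is an $L^\infty$ bound for $n<6+4\sqrt{\tau_-}$; see \cite{S,YZ}, and \cite{A} for general $L$. Cabr\'e, Sanch\'on and Spruck \cite{CSS} reached $n\le5$ assuming that $f'\le C_\sigma f^{1+\sigma}$ at infinity for every $\sigma>0$. Aghajani \cite{A} unified and improved these results by proving the a priori estimate
\begin{equation}\label{Ag}
H_{f,\beta}(u):=f(u)\int_0^uf(t)f''(t)e^{2\beta\Phi(t)}\,dt\in L^1(\Omega),\qquad0\le\beta<1.
\end{equation}
It gives an $L^\infty$ bound for $n\le5$ if $f'(t)\le C(tf(t))^{2-\sigma}$ at infinity for some $\sigma>0$, and for $n\le9$ if $\tau_+<2/(9-2\sqrt{14})\approx1.318$.

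The closest later work is that of Figalli and Franceschini \cite{FF} on local stable solutions for $L=\Delta$. From a weighted interior bound on $f'(u)f(u)^2$ they deduce that $f'(u)\in L^q_{\rm loc}$ for
\begin{equation}\label{qf}
q<q_f:=1+2\liminf_{t\to\infty}\frac{\log f(t)+\Phi(t)}{\log f'(t)}.
\end{equation}
They need two additional hypotheses: $f'(t)\ge c(\log t)^{2+\gamma}$ at infinity for some $c,\gamma>0$, and $f'(s)/f'(t)\le\omega(f(s)/f(t))$ for large $s<t$, where $\omega$ is a modulus of continuity. (Their setting also includes nonlinearities that blow up at a finite level, which we do not consider.)

Our two main estimates need no additional hypothesis. We call a constant \emph{structural} if it depends only on $n$, $\Omega$, $c_0$ and $C_0$.

\begin{thm}\label{T1}
There is a structural constant $\eps_0>0$ with the following property. Let $f$ satisfy \eqref{f1}--\eqref{f2}, let $0\le\beta<1$, and let $0\le\eps\le(1-\beta)\eps_0$. Then every semistable solution of \eqref{P} satisfies
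\begin{equation}\label{main}
\int_\Omega f'(u)f(u)^{2+2\eps}e^{2\beta\Phi(u)}\,dx+\big\|f(u)^{1+\eps}e^{\beta\Phi(u)}\big\|_{H^1(\Omega)}^2\le C,
\end{equation}
where $C$ depends only on $n,\Omega,c_0,C_0,f$ and $\beta$. The constant can be taken uniform over the nonlinearities $\lambda f$ with $\lambda$ in a compact subset of $(0,\infty)$.
\end{thm}

\begin{thm}\label{T2}
Let $f$ satisfy \eqref{f1} and let $0\le\eps\le\eps_0$. Then every semistable solution of \eqref{P} satisfies
\begin{equation}\label{univ}
\big\|f(u)^{1+\eps}\big\|_{H^1(\Omega)}\le C\|u\|_{L^1(\Omega)}^{1+\eps}
\end{equation}
with a structural constant $C$. In particular, $C$ does not depend on $f$.
\end{thm}

To compare \eqref{main} with \eqref{Ag}, note that $f$ and $\Phi$ are nondecreasing, so that
$$H_{f,\beta}(t)\le f'(t)f(t)^2e^{2\beta\Phi(t)}.$$
Theorem \ref{T1} therefore improves \eqref{Ag} in two ways. First, it controls the right-hand side of this inequality. That side can be much larger than the left, since the integral in \eqref{Ag} does not grow on intervals where $f$ is affine. Second, it gains the factor $f(u)^{2\eps}$. The gain has to vanish at least linearly as $\beta\uparrow1$. Indeed, for $L=\Delta$ and $f(t)=e^t$ on the unit ball of $\R^{10}$ one has $u^*=-2\log|x|$, and the integral in \eqref{main} is finite for $u^*$ only if $\eps<1-\beta$.

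Linear theory turns Theorem \ref{T2} into bounds for $u$.

\begin{cor}\label{C1}
Let $f$ satisfy \eqref{f1} and let $u$ be a semistable solution of \eqref{P}. The following hold, with structural constants in (a)--(c).\\
(a) In every dimension, $\|u\|_{H^1_0(\Omega)}\le C\|u\|_{L^1(\Omega)}$.\\
(b) If $n\le6$, then $\|u\|_{C^\alpha(\overline\Omega)}\le C\|u\|_{L^1(\Omega)}$ for some $\alpha>0$.\\
(c) If $n\ge7$, then $\|u\|_{L^q(\Omega)}\le C\|u\|_{L^1(\Omega)}$ for some $q>\frac{2n}{n-6}$.\\
(d) If $\Omega$ is of class $C^3$ and $A\in C^{1,1}(\overline\Omega)$, then in every dimension $\|u\|_{H^3(\Omega)}\le C\|u\|_{L^1(\Omega)}$, where $C$ depends only on $\Omega$ and $A$.
\end{cor}

Under \eqref{f2}, Theorem \ref{T1} bounds $f(u_\lambda)$ in $L^2(\Omega)$, and hence $u_\lambda$ in $H^1_0(\Omega)$, as $\lambda\uparrow\lambda^*$. All these estimates therefore pass to the limit. In particular, $u^*$ belongs to $H^1_0(\Omega)$ in every dimension and is bounded for $n\le6$. As far as we know, Theorems \ref{T1} and \ref{T2} are new even for the Laplacian on smooth domains. The $H^3$ regularity of $u^*$ was proved in the ball by Cabr\'e and Capella \cite{CC}.

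In view of \cite{CFRS,E2} one might expect part (b) to hold up to $n=9$. It does not.

\begin{thm}\label{T3}
Let $n\ge7$ and $0<s<\frac{n-6}2$. There are a function $a\in C^\infty((0,\infty))$, bounded between two positive constants, and a nonlinearity $f\in C^\infty([0,\infty))$ satisfying \eqref{f1}--\eqref{f2}, with the following property. For $L=\operatorname{div}(a(|x|)\nabla\,\cdot\,)$ on the unit ball, $\lambda^*=1$ and
$$C^{-1}|x|^{-s}\le1+u^*(x)\le C|x|^{-s},\qquad C^{-1}|x|^{-s-2}\le f(u^*(x))\le C|x|^{-s-2}.$$
\end{thm}

Thus $n\le6$ is exactly the range in which the extremal solution is bounded for all $L$ and $f$ satisfying \eqref{ell}--\eqref{f2}. Letting $s\uparrow\frac{n-6}2$ also shows that our exponents are sharp for $n\ge7$: neither $q>\frac{2n}{n-6}$ in Corollary \ref{C1}(c) nor $\eps_0>0$ can be chosen independently of the ellipticity constants. For the latter, note that $f(u^*)^{1+\eps}\in H^1\subset L^{2n/(n-2)}$ requires $(1+\eps)(s+2)<\frac{n-2}2$.

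Some condition on $f$ is therefore needed for an $L^\infty$ bound when $n\ge7$. Theorem \ref{T1} weakens the known ones.

\begin{cor}\label{C2}
Let $f$ satisfy \eqref{f1}--\eqref{f2} and let $u$ be a semistable solution of \eqref{P}. The following hold with constants independent of $u$.\\
(a) $\|f'(u)\|_{L^q(\Omega)}\le C$ for $1\le q<q_f$, and $\|u\|_{L^\infty(\Omega)}\le C$ if $n<2q_f$.\\
(b) If $\tau_+<\infty$ and $n<6+4/\sqrt{\tau_+}$, then $\|u\|_{L^\infty(\Omega)}\le C$. In particular this holds for all $n\le9$ if $\tau_+<\frac{16}9$.
\end{cor}

For the Dirichlet problem, part (a) gives the range \eqref{qf} up to the boundary and without either additional hypothesis of \cite{FF}. Part (b) was obtained in \cite{A} under the further assumption $\tau_->0$.

Let us describe the method. Following \cite{A,CR,N}, we use test functions $v=f(u)\psi(u)$. The identity \eqref{Qv} below and the weight $e^{\beta\Phi}$ come from \cite{A}. Those papers use only that the second variation is nonnegative at $v$. We also pair $v$, through the second variation, with a maximal function of $v$. This bounds a weighted integral of the flux of $u$ across its level sets. On the other hand, \eqref{st} prevents $\{u>t\}$ from filling most of a ball of radius much larger than $f'(t)^{-1/2}$. Hence a fixed part of the source $f(u)$ in $\{u>t\}$ must leave that set within such a distance, and the flux controls the source. The outcome is Proposition \ref{key}.

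\section{Preliminary estimates}
In this section $f$ satisfies \eqref{f1} and $u$ is a semistable solution. Unless stated otherwise, $C$ is structural, while $C_\delta$ and $c_\delta$ are positive constants that may also depend on a parameter $\delta$. Functions in $H^1_0$ are extended by zero. We write
$$\E(\phi,\eta)=\int A\nabla\phi\cdot\nabla\eta\,dx,\qquad Q(\phi,\eta)=\E(\phi,\eta)-\int_\Omega f'(u)\phi\eta\,dx,\qquad\Gamma=A\nabla u\cdot\nabla u,$$
and $\E(\phi)=\E(\phi,\phi)$, $Q(\phi)=Q(\phi,\phi)$. By \eqref{st}, $0\le Q(\phi)\le\E(\phi)$ on $H^1_0(\Omega)$. In particular, $Q$ satisfies the Cauchy--Schwarz inequality.

Let $d(x)=\operatorname{dist}(x,\R^n\setminus\Omega)$. A bounded Lipschitz domain satisfies uniform interior and exterior cone conditions. Hence there are $\theta\in(0,1)$ and $\ell>0$ such that every $x\in\Omega$ has a unit vector $e$ with
\begin{equation}\label{cone}
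d(x+se)\ge\theta s\qquad(0\le s\le\ell),
\end{equation}
and such that
\begin{equation}\label{ext}
|B_s(y)\setminus\Omega|\ge\theta|B_s|\qquad(y\in\partial\Omega,\ s>0).
\end{equation}

We need the following classical facts. Part (i) is the weak Harnack inequality \cite[Theorem 8.18]{GT}, applied along finite chains of balls. For (ii) and (iii) see \cite[Theorems 8.15, 8.16 and 8.29]{GT} and \cite{St}.

\begin{prop}\label{lin}
Let $U$ be a bounded connected open set on which \eqref{ell} holds. The constants below depend on $A$ only through $c_0$ and $C_0$.\\
(i) If $E,E'\subset U$ are compact, $0\le w\in H^1(U)$ and $Lw\le0$, then $\int_{E'}w\le Cw(x)$ for a.e. $x\in E$, with $C$ independent of $w$.\\
(ii) Let $w\in H^1_0(U)$ and $-Lw=g\in L^p(U)$. If $p>\frac n2$, then $\|w\|_{L^\infty}\le C\|g\|_{L^p}$; if moreover $U$ is Lipschitz, then $\|w\|_{C^\alpha(\overline U)}\le C\|g\|_{L^p}$ for some $\alpha>0$. If $2\le p<\frac n2$, then $\|w\|_{L^{np/(n-2p)}}\le C\|g\|_{L^p}$.\\
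(iii) Let $w\in H^1_0(U)$ and $-Lw=cw+g$, where $c,g\in L^p(U)$ and $p>\frac n2$. Then $\|w\|_{L^\infty}\le C(\|w\|_{L^2}+\|g\|_{L^p})$, where $C$ also depends on an upper bound for $\|c\|_{L^p}$.
\end{prop}

\begin{lem}\label{barrier}
Let $U$ be as in Proposition \ref{lin}, let $B$ be a ball whose double $2B$ lies in $U$, and let $Z\subset B$ be measurable with $|Z|\ge|B|/2$. Let $\zeta\in H^1_0(U)$ solve $-L\zeta=\mathbf 1_Z$, and let $E\subset U$ be compact. Then $0\le\zeta\le C$ in $U$ and $\zeta\ge c>0$ on $E$, where $C$ and $c$ depend only on $U,B,E,c_0,C_0$.
\end{lem}
\begin{proof}
The first claim follows from the maximum principle and Proposition \ref{lin}(ii). Fix $\eta\in C_c^\infty(2B)$ with $\eta=1$ on $B$. Then
$$\tfrac14|B|^2\le|Z|^2=\E(\zeta,\eta)^2\le\E(\eta)\E(\zeta)\le C\int_B\zeta\,dx,$$
and Proposition \ref{lin}(i) gives the lower bound.
\end{proof}

For $0\le v\in H^1_0(\Omega)$ and $s>0$ define
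$$v_s(x)=\frac1{|B_s|}\int_{B_s(x)}v,\qquad m_v(x)=\sup_{s>0}\frac1{|B_s|}\int_{B_s(x)}|\nabla v|,\qquad v^\sharp(x)=\sup_{s>0}\ \min\Big\{1,\frac{d(x)}s\Big\}v_s(x).$$
By the Hardy--Littlewood maximal theorem, $\|m_v\|_{L^2}^2\le C\E(v)$. The next lemma is a variant of Haj\l asz's pointwise Hardy inequality \cite{H} and of Kinnunen's theorem on maximal functions of Sobolev functions \cite{K}.

\begin{lem}\label{max}
Let $0\le v\in H^1_0(\Omega)$.\\
(i) For every $s>0$ we have $v\le v_s\mathbf 1_{\{d\ge3s\}}+Cs\,m_v$ a.e. in $\Omega$.\\
(ii) $v^\sharp\in H^1_0(\Omega)$ and $\E(v^\sharp)\le C\E(v)$.
\end{lem}
\begin{proof}
Differentiating $v_s(x)=|B_1|^{-1}\int_{B_1}v(x+sy)\,dy$ gives $|\nabla v_s|\le m_v$ and $|\partial_sv_s|\le m_v$. Hence $|v-v_s|\le s\,m_v$ at Lebesgue points of $v$. If $x\in\Omega$ and $d(x)<3s$, then $B_{4s}(x)$ contains a ball of radius $s$ centred on $\partial\Omega$. By \eqref{ext}, $v$ vanishes on at least the fraction $4^{-n}\theta$ of $B_{4s}(x)$, so Poincar\'e's inequality yields
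\begin{equation}\label{hardy}
v_s(x)\le4^nv_{4s}(x)\le Cs\,m_v(x)\qquad\text{if }d(x)<3s.
\end{equation}
This proves (i).

The function $w_s=\min\{1,d/s\}v_s$ is Lipschitz and vanishes outside $\Omega$, so it lies in $H^1_0(\Omega)$. By \eqref{hardy},
$$|\nabla w_s|\le m_v+s^{-1}v_s\mathbf 1_{\{d<s\}}\le Cm_v\qquad\text{a.e. in }\Omega.$$
The maximum of finitely many $w_s$ obeys the same gradient bound. Since $w_s(x)$ is continuous in $s$, the supremum defining $v^\sharp$ may be taken over rational $s$. Thus $v^\sharp$ is the increasing limit of a sequence in $H^1_0(\Omega)$ with energies at most $C\E(v)$, and (ii) follows.
\end{proof}

For $t>0$ define a bounded linear functional on $H^1_0(\Omega)$ by
$$\mu_t(\phi)=\int_{\{u>t\}}\big(f(u)\phi-A\nabla u\cdot\nabla\phi\big)\,dx.$$
For smooth data and a regular value $t$, it is the integral of $\phi$ against the flux of $u$ across $\{u=t\}$. In general we have
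\begin{equation}\label{pos}
\mu_t(\phi)\ge0\qquad\text{if }0\le\phi\in H^1_0(\Omega).
\end{equation}
Indeed, by truncation we may assume that $\phi$ is bounded. Let $g_j(s)=\min\{1,j(s-t)_+\}$. Testing \eqref{P} with $g_j(u)\phi$ gives
$$\int_\Omega g_j(u)\big(f(u)\phi-A\nabla u\cdot\nabla\phi\big)\,dx=\int_\Omega g_j'(u)\Gamma\phi\,dx\ge0,$$
and we let $j\to\infty$.

The next lemma bounds the source near a point by the flux near that point.

\begin{lem}\label{flux}
There are structural constants $\Lambda>0$ and $N\ge1$ with the following property. Let $t>0$ satisfy $f'(t)\ge\Lambda$, put $r=f'(t)^{-1/2}$, and let $0<\delta<1$ and $d(x)\ge2\delta r$. If $0\le\phi\in H^1_0(\Omega)$ and $\phi\ge\min\{1,d/r\}$ in $B_{Nr}(x)$, then
\begin{equation}\label{loc}
\int_{B_{\delta r}(x)\cap\{u>t\}}f(u)\,dy\le C_\delta\,\mu_t(\phi).
\end{equation}
\end{lem}
\begin{proof}
Fix $k\ge1$ with $k^2\ge2^{n+1}C_0$, and set $\Lambda=(3k/(\theta\ell))^2$ and $N=5k/\theta$. Then $3kr/\theta\le\ell$. With $e$ as in \eqref{cone}, let
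$$z=x+\frac{3kr}\theta e,\qquad B=B_{kr}(z),\qquad Z=B\cap\{u\le t\}.$$
We have $d(z)\ge3kr$. Apply \eqref{st} to a cutoff that equals $1$ on $B$, vanishes outside $2B$ and has gradient at most $1/(kr)$. Since $f'(u)\ge r^{-2}$ on $\{u>t\}$, we get
$$r^{-2}|B\setminus Z|\le C_0(kr)^{-2}2^n|B|.$$
Thus $|Z|\ge|B|/2$.

On the segment $[x,z]$ we have $d(x+se)\ge\max\{\theta s,\,2\delta r-s\}\ge\theta\delta r$. Therefore the connected open set
$$U=B_{3\delta r/2}(x)\ \cup\ \{y:\operatorname{dist}(y,[x,z])<\theta\delta r/2\}\ \cup\ 2B$$
satisfies
\begin{equation}\label{U}
U\subset B_{Nr}(x)\cap\{d\ge\theta\delta r/2\}.
\end{equation}
Let $\zeta\in H^1_0(U)$ solve $-L\zeta=r^{-2}\mathbf 1_Z$ in $U$. A rigid motion followed by dilation by $1/r$ takes $U$, $B$ and $B_{\delta r}(x)$ to sets that depend only on $n,k,\theta,\delta$, and it preserves \eqref{ell}. Lemma \ref{barrier} therefore gives
\begin{equation}\label{zeta}
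0\le\zeta\le C_\delta\ \text{ in }U,\qquad\zeta\ge c_\delta\ \text{ in }B_{\delta r}(x).
\end{equation}

The function $(u-t)_+\min\{1,j\zeta\}$ belongs to $H^1_0(U)$ and vanishes on $Z$. Using it in the equation for $\zeta$, we find
$$\int_U\min\{1,j\zeta\}\,A\nabla\zeta\cdot\nabla(u-t)_+\,dy=-j\int_{U\cap\{\zeta<1/j\}}(u-t)_+\,A\nabla\zeta\cdot\nabla\zeta\,dy\le0.$$
Since $\nabla\zeta=0$ a.e. on $\{\zeta=0\}$, letting $j\to\infty$ gives $\int_{\{u>t\}}A\nabla u\cdot\nabla\zeta\,dy\le0$. Hence
$$c_\delta\int_{B_{\delta r}(x)\cap\{u>t\}}f(u)\,dy\le\int_{\{u>t\}}f(u)\zeta\,dy\le\mu_t(\zeta).$$
Finally, $\zeta\le C_\delta\phi$ by \eqref{U} and \eqref{zeta}, so $\mu_t(\zeta)\le C_\delta\mu_t(\phi)$ by \eqref{pos}.
\end{proof}

\begin{lem}\label{level}
Let $t>0$ satisfy $f'(t)\ge\Lambda$. For $0<\delta<1$ and $0\le v\in H^1_0(\Omega)$,
\begin{equation}\label{lev}
\int_{\{u>t\}}f(u)v\,dx\le C_\delta\,\mu_t(v^\sharp)+\frac{C\delta}{\sqrt{f'(t)}}\int_{\{u>t\}}f(u)\,m_v\,dx,
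\end{equation}
where $C$ does not depend on $\delta$.
\end{lem}
\begin{proof}
Let $r=f'(t)^{-1/2}$. Choose $\rho\in C_c^\infty(B_{2Nr})$ with $0\le\rho\le1$ and $\rho=1$ on $B_{Nr}$, and put
$$\phi_x(y)=\min\{1,d(y)/r\}\,\rho(y-x).$$
Apply \eqref{loc} with $\phi=\phi_x$, multiply by $v(x)$, and integrate over $\{x:d(x)\ge2\delta r\}$. This set contains $B_{\delta r}(y)$ whenever $d(y)\ge3\delta r$, and $\mu_t(\phi_x)\ge0$ for every $x\in\R^n$. Fubini's theorem therefore gives
$$|B_{\delta r}|\int_{\{u>t\}\cap\{d\ge3\delta r\}}f(u)v_{\delta r}\,dy\le C_\delta\int_{\R^n}v(x)\mu_t(\phi_x)\,dx=C_\delta\,\mu_t\big(\min\{1,d/r\}\,(\rho*v)\big).$$
Moreover,
$$\min\{1,d/r\}\,(\rho*v)\le2N\min\Big\{1,\frac d{2Nr}\Big\}|B_{2Nr}|\,v_{2Nr}\le2N|B_{2Nr}|\,v^\sharp.$$
By \eqref{pos} we obtain
$$\int_{\{u>t\}\cap\{d\ge3\delta r\}}f(u)v_{\delta r}\,dy\le C_\delta\,\mu_t(v^\sharp).$$
Now \eqref{lev} follows from Lemma \ref{max}(i) with $s=\delta r$.
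\end{proof}

We can now prove the inequality on which Theorems \ref{T1} and \ref{T2} rest.

\begin{prop}\label{key}
Let $\psi\in C^1([0,\infty))$ be nondecreasing with $\psi(0)=0$, and set
$$v=f(u)\psi(u),\qquad D=\int_\Omega f(u)^2\psi'(u)^2\,\Gamma\,dx.$$
Then
\begin{equation}\label{old}
\int_\Omega f(u)f''(u)\psi(u)^2\,\Gamma\,dx\le D,
\end{equation}
and there is a structural constant $K\ge1$ such that
\begin{equation}\label{new}
\E(v)^{1/2}\le K\big(D^{1/2}+\|v\|_{L^2(\Omega)}\big).
\end{equation}
\end{prop}
\begin{proof}
The function $h=f'\psi$ is $C^1$ and nondecreasing, and $h(0)=0$. In integrals over $\Omega$ we omit the argument $u$. We have $0\le v\in H^1_0(\Omega)\cap L^\infty(\Omega)$ and
\begin{equation}\label{alg}
\nabla v=(h+f\psi')(u)\nabla u,\qquad h(u)f(u)=f'(u)v.
\end{equation}
Testing \eqref{P} with $h(u)v$ gives
$$\int_\Omega f'v^2\,dx=\int_\Omega\big(ff''\psi^2+h^2+2hf\psi'\big)\Gamma\,dx.$$
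Subtracting this from $\E(v)=\int_\Omega(h+f\psi')^2\Gamma\,dx$, we get
\begin{equation}\label{Qv}
0\le Q(v)=D-\int_\Omega ff''\psi^2\,\Gamma\,dx\le D.
\end{equation}
This proves \eqref{old}.

Next we bound the fluxes. By Fubini's theorem and \eqref{alg},
$$\int_0^\infty h'(t)\mu_t(v^\sharp)\,dt=\int_\Omega h\,\big(fv^\sharp-A\nabla u\cdot\nabla v^\sharp\big)\,dx=-Q(v,v^\sharp)+\int_\Omega f\psi'A\nabla u\cdot\nabla v^\sharp\,dx.$$
By the Cauchy--Schwarz inequality and \eqref{Qv}, each of the last two terms is at most $D^{1/2}\E(v^\sharp)^{1/2}$. Hence, by Lemma \ref{max}(ii),
\begin{equation}\label{fl}
\int_0^\infty h'(t)\mu_t(v^\sharp)\,dt\le CD^{1/2}\E(v)^{1/2}.
\end{equation}
The integrand on the left is nonnegative by \eqref{pos}.

The set $J=\{t>0:f'(t)>\Lambda\}$ is empty or a half-line $(T,\infty)$. We have $h\le\Lambda\psi$ on $[0,\infty)\setminus J$, while on $J$
$$\frac{h'}{\sqrt{f'}}=\frac{f''\psi}{\sqrt{f'}}+\sqrt{f'}\,\psi'\le2\big(\sqrt{f'}\,\psi\big)'.$$
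Since $\psi$ is nondecreasing, it follows that for every $s\ge0$
\begin{equation}\label{one}
h(s)\le\Lambda\psi(s)+\int_{J\cap(0,s)}h'(t)\,dt,\qquad\int_{J\cap(0,s)}\frac{h'(t)}{\sqrt{f'(t)}}\,dt\le2\sqrt{f'(s)}\,\psi(s).
\end{equation}
We use the first inequality in \eqref{one}, then \eqref{lev}, and then \eqref{fl} and the second inequality in \eqref{one}. This gives
\begin{align*}
\int_\Omega f'v^2\,dx=\int_\Omega hfv\,dx&\le\Lambda\int_\Omega v^2\,dx+\int_Jh'(t)\int_{\{u>t\}}f(u)v\,dx\,dt\\
&\le\Lambda\int_\Omega v^2\,dx+C_\delta D^{1/2}\E(v)^{1/2}+C\delta\int_\Omega\sqrt{f'}\,v\,m_v\,dx.
\end{align*}
By \eqref{st} and the maximal theorem, the last integral is at most $\E(v)^{1/2}\|m_v\|_{L^2}\le C\E(v)$. Adding \eqref{Qv}, we arrive at
$$\E(v)\le D+\Lambda\|v\|_{L^2}^2+C_\delta D^{1/2}\E(v)^{1/2}+C_1\delta\,\E(v),$$
where $C_1\ge1$ is structural and independent of $\delta$. Taking $\delta=1/(2C_1)$ and using Young's inequality proves \eqref{new}.
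\end{proof}

\section{Proof of the main results}
We set $\eps_0=1/(2K)$, with $K$ as in Proposition \ref{key}. The proofs of Theorems \ref{T1} and \ref{T2} share a first step, which uses only \eqref{f1}.

Fix a nondecreasing $\chi\in C^1([0,\infty))$ with $\chi(0)=0$, $\chi=1$ on $[1,\infty)$ and $\chi'\le2$. For $0\le\beta<1$ and $0\le\eps\le(1-\beta)\eps_0$, let
$$\Psi=f^\eps e^{\beta\Phi},\qquad\psi=\chi\Psi,\qquad v=f(u)\psi(u).$$
Then $\psi$ is admissible in Proposition \ref{key}, and
\begin{equation}\label{split}
f\psi'=\eps f'\psi+\beta\sqrt{ff''}\,\psi+f\Psi\chi'.
\end{equation}
On $\{u\ge1\}$ we have $f(u)\le1+f(u)^{1+\eps}\le1+v$. Testing \eqref{P} with $\min\{u,1\}$ therefore gives
\begin{equation}\label{low}
\int_{\{u<1\}}\Gamma\,dx\le\int_\Omega f(u)\,dx\le\int_\Omega\big(f(1)+1+v\big)\,dx.
\end{equation}
Also, $\int_\Omega f'(u)^2\psi(u)^2\Gamma\,dx\le\E(v)$ by \eqref{alg}. We apply Minkowski's inequality in $L^2(\Gamma\,dx)$ to \eqref{split} and use \eqref{old} and \eqref{low}. The result is
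$$D^{1/2}\le\eps\,\E(v)^{1/2}+\beta D^{1/2}+2f(1)\Psi(1)\|f(u)\|_{L^1}^{1/2}.$$
Since $\eps/(1-\beta)\le1/(2K)$, inserting this in \eqref{new} yields
\begin{equation}\label{common}
\E(v)^{1/2}\le2K\|v\|_{L^2}+\frac{4K}{1-\beta}\,f(1)\Psi(1)\Big(\int_\Omega\big(f(1)+1+v\big)\,dx\Big)^{1/2}.
\end{equation}

\medskip\noindent{\bf Proof of Theorem \ref{T1}}\\
Here constants may depend on $f$ and $\beta$. By \eqref{common},
$$\E(v)\le C_2\Big(1+\int_\Omega v^2\,dx\Big).$$
Convexity and \eqref{f2} give $f'(t)\to\infty$, so there is $S$ with $f'(S)\ge2C_2$. Splitting $\Omega$ at the level $S$ and using \eqref{st},
$$C_2\int_\Omega v^2\,dx\le C_2f(S)^2\Psi(S)^2|\Omega|+\frac12\int_\Omega f'(u)v^2\,dx\le C+\frac12\E(v).$$
Therefore
$$\int_\Omega f'(u)v^2\,dx\le\E(v)\le C.$$
The function $w=f(u)^{1+\eps}e^{\beta\Phi(u)}$ equals $v$ on $\{u\ge1\}$. On $\{u<1\}$ we have $w+f'(u)\le C$ and $|\nabla w|^2\le C\Gamma$, and $\int_{\{u<1\}}\Gamma\,dx\le C$ by \eqref{low}. This proves \eqref{main}.

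Replacing $f$ by $\lambda f$ does not change $\Phi$. Hence $C_2$, $S$ and the other constants above can be chosen uniformly for $\lambda$ in a compact subset of $(0,\infty)$.\qed

\medskip\noindent{\bf Proof of Theorem \ref{T2}}\\
Here all constants are structural. Fix a ball $B$ with $2B\subset\Omega$, and let $t_0=\operatorname{ess\,inf}_Bu$. Since $u\not\equiv0$, Proposition \ref{lin}(i) shows that $t_0>0$. Clearly $t_0\le|B|^{-1}\|u\|_{L^1}$. The function $u/t_0$ is a semistable solution for the nonlinearity $f(t_0\,\cdot)/t_0$, which satisfies \eqref{f1}. It therefore suffices to assume $t_0=1$ and prove $\|f(u)^{1+\eps}\|_{H^1}\le C$.

By Proposition \ref{lin}(i), $\int_Bu\le C$. Let $\zeta\in H^1_0(\Omega)$ solve $-L\zeta=\mathbf 1_B$. Then $\int_\Omega f(u)\zeta=\int_Bu\le C$, and Lemma \ref{barrier} gives
\begin{equation}\label{L1}
\int_Ef(u)\,dx\le C_E\qquad\text{for every compact }E\subset\Omega,
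\end{equation}
where $C_E$ depends only on $E$ and the structural data. Since $u\ge1$ on $B$, we get $f(1)\le C$. Applying \eqref{st} to a fixed cutoff supported in $B$ gives $f'(1)\le C$. Now \eqref{common} with $\beta=0$ yields
$$\E(v)\le C_3\Big(1+\int_\Omega v^2\,dx\Big),\qquad v=\chi(u)f(u)^{1+\eps}.$$
For $M\ge1$ and compact $E\subset\Omega$, the inequalities of H\"older and Sobolev and \eqref{L1} give
\begin{align*}
\int_\Omega v^2\,dx&\le M^{2+2\eps_0}|\Omega|+|\{f(u)>M\}|^{1/n}\|v\|_{L^{2n/(n-1)}}^2\\
&\le M^{2+2\eps_0}|\Omega|+C\Big(|\Omega\setminus E|+\frac{C_E}M\Big)^{1/n}\E(v).
\end{align*}
Choose first $E$ and then $M$ so that the coefficient of $\E(v)$ is at most $1/(2C_3)$. Both choices are structural, and we obtain $\E(v)\le C$.

On $\{u\ge1\}$ we have $f(u)^{1+\eps}=v$. On $\{u<1\}$ the bounds for $f(1)$ and $f'(1)$ give $f(u)^{1+\eps}\le C$ and $|\nabla f(u)^{1+\eps}|^2\le C\Gamma$. Estimate \eqref{low} completes the proof.\qed

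\medskip\noindent{\bf Proof of Corollary \ref{C1}}\\
Theorem \ref{T2} with $\eps=0$ gives $\|Lu\|_{H^1}\le C\|u\|_{L^1}$. This implies (a) by the energy estimate, and (d) by global $H^3$ regularity for the linear Dirichlet problem \cite[Theorem 8.13]{GT}. It also gives (b) for $n=2$, by Proposition \ref{lin}(ii) with $p=2$.

For $n\ge3$, Theorem \ref{T2} with $\eps=\eps_0$ and Sobolev's inequality give
$$\|f(u)\|_{L^{p_0}}\le C\|u\|_{L^1},\qquad p_0=\frac{2n(1+\eps_0)}{n-2}.$$
We have $p_0>\frac n2$ exactly when $n<6+4\eps_0$, so Proposition \ref{lin}(ii) proves (b). If $n\ge7$, choose $p$ with $\frac{2n}{n-2}<p<\min\{p_0,\frac n2\}$. Then $q=\frac{np}{n-2p}>\frac{2n}{n-6}$, and the same proposition proves (c).\qed

\medskip\noindent{\bf Proof of Theorem \ref{T3}}\\
The example is invariant under a discrete group of dilations, and its nonlinearity is close to a piecewise affine function. Put
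$$p=1+\frac2s,\qquad\gamma=\frac ns-p.$$
Then $\gamma-(2p-1)=\frac{n-6}s-2>0$, so we can fix $b>1$ with
\begin{equation}\label{b}
4b^{2p-1}\le b^\gamma.
\end{equation}
We say that a function $g$ on $(0,\infty)$ has \emph{degree} $\alpha$ if $g(bt)=b^\alpha g(t)$ for all $t$. A positive continuous function of degree $\alpha$ lies between two positive multiples of $t^\alpha$.

\emph{Step 1: two convex functions.} Let $F_0$ and $G_0$ be affine on each interval $[b^k,b^{k+1}]$, $k\in\mathbb Z$, with
$$F_0(b^k)=(b^p)^k,\qquad G_0(b^k)=(2b^p)^k.$$
Both are positive and increasing, and they are convex because $p>1$. Take $0\le\rho\in C_c^\infty((0,1))$ with $\int\rho=1$. For $0<\sigma<\frac12\log b$ define
$$F(t)=\int F_0(te^{-\sigma y})\rho(y)\,dy,\qquad G(t)=\int G_0(te^{\sigma y})\rho(y)\,dy,\qquad W=G'F-GF'.$$
The functions $F$ and $G$ are smooth, positive, increasing and convex, and
$$F(bt)=b^pF(t),\qquad G(bt)=2b^pG(t),\qquad W(bt)=2b^{2p-1}W(t).$$
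The corners of $F_0$ are smoothed to the right, and those of $G_0$ to the left. So $F''=0$ on $[b^{-1/2},1]$ and $G''=0$ on $[1,b^{1/2}]$, whence
\begin{equation}\label{W}
W'=FG''\ge0\ \text{ on }[b^{-1/2},1],\qquad W'=-GF''\le0\ \text{ on }[1,b^{1/2}].
\end{equation}
On $(1,b)$ the function $G_0'F_0-G_0F_0'$ is constant and equals $b^p/(b-1)$. Hence, as $\sigma\to0$,
$$W(b^{1/2})\to\frac{b^p}{b-1},\qquad W(1)\to G_0'(1+)-F_0'(1-)<\frac{2b^p}{b-1}.$$
Fix $\sigma$ so small that $W(b^{1/2})>0$ and $W(1)<2W(b^{1/2})$. By scaling, $W(b^{-1/2})>0$. By \eqref{W} and scaling again, $W>0$ on $(0,\infty)$. Moreover, by \eqref{W} and \eqref{b},
\begin{equation}\label{I}
I:=\int_{b^{-1/2}}^{b^{1/2}}\frac{FG''}W\,dt=\log\frac{W(1)}{W(b^{-1/2})}<\log(4b^{2p-1})\le\gamma\log b.
\end{equation}

\emph{Step 2: the operator and the solution.} By \eqref{I}, $\kappa:=\gamma-I/\log b$ is positive. Define
$$q(t)=\frac{F(t)G''(t)}{W(t)}+\frac\kappa t,\qquad P(t)=P_1\exp\Big(-\int_1^tq\Big),\qquad R(t)=\Big(n\int_t^\infty\frac{-P'}F\Big)^{1/n}.$$
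The function $q$ is positive of degree $-1$, and $\int_t^{bt}q=\gamma\log b$ for every $t$. Thus $P$ has degree $-\gamma$, and $-P'/F$ is positive of degree $-1-n/s$. So $R$ is well defined, has degree $-1/s$, and satisfies
$$R^{n-1}R'=P'/F<0.$$
In particular, $R$ is a decreasing diffeomorphism of $(0,\infty)$. Choose $P_1>0$ so that $R(1)=1$. Let $w$ be the inverse function of $R$, and define $a$ by
$$a(R(t))=-\frac{P(t)R'(t)}{R(t)^{n-1}}.$$
The right-hand side is smooth and positive, and has degree $-\gamma-\frac1s-1+\frac{n-1}s=0$. Hence $a$ is smooth and lies between two positive constants.

By construction, $r^{n-1}a(r)w'(r)=-P(w(r))$. Consequently, for every smooth $\varphi$ and $x\ne0$,
\begin{equation}\label{rad}
-L\big[\varphi(w(|x|))\big]=\frac{(P\varphi')'}{R^{n-1}R'}=F\Big(\varphi'-\frac{\varphi''}q\Big),
\end{equation}
where the right-hand sides are evaluated at $t=w(|x|)$. Set
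$$u(x)=w(|x|)-1,\qquad f(t)=F(1+t).$$
Then $f$ is smooth and satisfies \eqref{f1}--\eqref{f2}. The functions $1+u$, $|\nabla u|$ and $f(u)$ are comparable to $|x|^{-s}$, $|x|^{-s-1}$ and $|x|^{-s-2}$ respectively. In particular $u\in H^1_0(B_1)$ and $f(u)\in L^2(B_1)$. By \eqref{rad} with $\varphi(t)=t$, we have $-Lu=f(u)$ away from the origin. Since $C_c^\infty(B_1\setminus\{0\})$ is dense in $H^1_0(B_1)$, the equation holds weakly in $B_1$.

\emph{Step 3: stability.} Let $g(x)=G(w(|x|))>0$. By \eqref{rad}, in $B_1\setminus\{0\}$,
$$-Lg-f'(u)g=W-\frac{FG''}q=\frac{\kappa W}{tq}>0.$$
Write this positive function as $Vg$. For $\eta\in C_c^\infty(B_1\setminus\{0\})$ we have $|\nabla\eta|^2\ge\nabla g\cdot\nabla(\eta^2/g)$. Multiplying by $a$ and integrating by parts gives
\begin{equation}\label{strict}
\E(\eta)\ge\int_{B_1}\big(f'(u)+V\big)\eta^2\,dx,\qquad V>0.
\end{equation}
By density and Fatou's lemma, \eqref{strict} holds for all $\eta\in H^1_0(B_1)$.

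\emph{Step 4: $u$ is the extremal solution.} We use the concave truncation of \cite{BCMR} and the comparison argument of \cite{BV}. For $0<\lambda<1$ define $\varphi$ by
$$\int_0^{\varphi(t)}\frac{d\xi}{f(\xi)}=\lambda\int_0^t\frac{d\xi}{f(\xi)}.$$
Then $0\le\varphi(t)\le t$, and $\varphi$ is bounded because $1/f$ is integrable on $(0,\infty)$. Also,
$$\varphi'(t)=\frac{\lambda f(\varphi(t))}{f(t)}\in(0,1),\qquad\varphi''(t)=\varphi'(t)\,\frac{\lambda f'(\varphi(t))-f'(t)}{f(t)}\le0.$$
Hence $\varphi(u)\in H^1_0(B_1)\cap L^\infty(B_1)$, and $-L\varphi(u)\ge\lambda f(\varphi(u))$ away from the origin and therefore weakly in $B_1$. Monotone iteration starting from $0$ produces the bounded minimal solution $u_\lambda\le\varphi(u)\le u$. Thus $\lambda^*\ge1$.

Since $f(u_\lambda)\le f(u)\in L^2$, as $\lambda\uparrow1$ the functions $u_\lambda$ increase to a weak solution $\underline u\in H^1_0(B_1)$ of $-L\underline u=f(\underline u)$. Put $z=u-\underline u\ge0$. By convexity,
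$$\E(z)=\int_{B_1}\big(f(u)-f(\underline u)\big)z\,dx\le\int_{B_1}f'(u)z^2\,dx,$$
and \eqref{strict} forces $z=0$. So $u_\lambda\uparrow u$ as $\lambda\uparrow1$. If $\lambda^*>1$, then $u$ would lie below the bounded function $u_1$, which is false. Therefore $\lambda^*=1$ and $u^*=u$.\qed

\medskip\noindent{\bf Proof of Corollary \ref{C2}}\\
As in \cite{A,CSS}, write the equation as $-Lu=c(x)u+f(0)$, where $c=(f(u)-f(0))/u$. By convexity $0\le c\le f'(u)$, and $c\le f(u)$ on $\{u\ge1\}$. Theorem \ref{T1} bounds $f(u)$, and hence $u$, in $L^2(\Omega)$. By Proposition \ref{lin}(iii), an $L^\infty$ bound for $u$ follows from an $L^q$ bound for $c$ with some $q>\frac n2$.

(a) Given $1\le q<q_f$, choose $\beta\in(0,1)$ with $q-1<\beta(q_f-1)$. For large $t$ we have $f(t)\ge1$ and $(q-1)\log f'(t)\le2\beta(\log f(t)+\Phi(t))$. Hence
$$f'(t)^q\le f'(t)f(t)^2e^{2\beta\Phi(t)}\qquad\text{for large }t,$$
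and \eqref{main} bounds $f'(u)$ in $L^q(\Omega)$. If $n<2q_f$, we may take $q>\frac n2$.

(b) Choose $\tau>\tau_+$ and $\beta\in(0,1)$ such that $q:=3+2\beta/\sqrt\tau>\frac n2$. For large $t$ we have $ff''\le\tau f'^2$. As observed in \cite{A}, this gives $\sqrt{f''/f}\ge\tau^{-1/2}f''/f'$, and so $f'(t)^{1/\sqrt\tau}\le Ce^{\Phi(t)}$. Therefore, on $\{u\ge1\}$,
$$c^q\le f(u)^2f'(u)^{1+2\beta/\sqrt\tau}\le Cf'(u)f(u)^2e^{2\beta\Phi(u)}.$$
Since $c\le f'(1)$ on $\{u<1\}$, estimate \eqref{main} bounds $c$ in $L^q(\Omega)$.\qed

\end{document}
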